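\documentclass[12pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{cnstr}[thm]{Construction}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\SP}{\mathbb S}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Perf}{Perf}

\title{Topological cyclic homology of the image of $J$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
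\begin{abstract}
For $p\geq7$, we compute the mod $(p,v_1)$ $\TC$ of $j_\zeta$ and of all of
its extensions $j_{\zeta,k}$. We deduce the mod $(p,v_1)$ algebraic $K$-theory
of the $K(1)$-local sphere in every degree, as an $\FF_p[v_2]$-module. To do
this we refine Lee and Levy's computation of $\THH(j_\zeta)/(p,v_1)$ by
analyzing the circle action and the Frobenius. Unlike the homotopy ring, these
distinguish the Adams operation from a trivial action: for example,
$\TC(j_\zeta)/(p,v_1)$ has infinite-dimensional $v_2$-torsion. We also show
that the map $K(\FF_p)\to K(j_\zeta)$ in the localization sequence is not null.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ausoni and Rognes computed the mod $(p,v_1)$ algebraic $K$-theory of the Adams
summand $\ell_p$ as part of a program to understand $K(L_{K(1)}\SP)$ by Galois
descent \cite{AR}. Burklund, Hahn, Levy and Schlank showed that this descent
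fails, and that $L_{T(2)}K(L_{K(1)}\SP)$ is a counterexample to the telescope
conjecture \cite{BHLS}. A computation of its homotopy groups therefore has to
proceed differently.

Levy \cite{Levy} provided a route through trace methods. Let $\ZZ$ act on
$\ell_p$ by $\Psi^{1+p}$, and put $j_{\zeta,k}=\ell_p^{hp^k\ZZ}$,
$j_\zeta=j_{\zeta,0}$ and $\ZZ_\zeta=\ZZ_p^{B\ZZ}$. By
\cite[Theorem A]{Levy}, there is a cofiber sequence and an equivalence
\begin{equation}\label{eq:levy}
K(\FF_p)\to K(j_\zeta)\to K(L_{K(1)}\SP),\qquad
K(j_\zeta)\simeq K(\ZZ_p)\times_{\TC(\ZZ_\zeta)}\TC(j_\zeta),
\end{equation}
and the map $K(\FF_p)\to K(j_\zeta)$ is zero on homotopy groups. Levy asked for
the homotopy groups of $\TC(j_\zeta)$ modulo $(p,v_1)$ or $(p,v_1,v_2)$
\cite[Section 1]{Levy}, and whether $K(\FF_p)\to K(j_\zeta)$ is null
\cite[Question 4.1]{Levy}. As a step towards the first question, the main
theorem of Lee and Levy \cite{LL} gives, at odd primes,
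\begin{equation}\label{eq:LL}
\pi_*\THH(j_\zeta)/(p,v_1)\cong
C(\ZZ_p)\otimes\Lambda[\zeta,\lambda_1,\lambda_2]\otimes\FF_p[\mu].
\end{equation}
Here $C(U)$ is the ring of continuous functions $U\to\FF_p$, and $|\zeta|=-1$,
$|\lambda_i|=2p^i-1$, $|\mu|=2p^2$. The trivial action on $\ell_p$ gives the
same ring.

In this paper we carry \eqref{eq:LL} from $\THH$ to $\TC$ and $K$-theory, and
answer both questions for $p\geq7$. Write $C=C(\ZZ_p)$ and $C'=C(p\ZZ_p)$, and
regard functions on clopen subsets of $\ZZ_p$ as elements of $C$ by extending
by zero. Let $\phi\colon C\to C'$ be the isomorphism $(\phi f)(pa)=f(a)$. Put
\[
Q=C'/(\phi-1)C',\qquad \overline Q=\ker(\mathrm{ev}_0\colon Q\to\FF_p).
\]
Both spaces have countably infinite dimension. Degrees of classes can be read
off from their names, with $|t|=-2$ and $|\partial|=-1$.

\begin{thm}\label{thm:TC}
Let $p\geq7$. Then $\pi_*\TC(j_\zeta)/(p,v_1,v_2)$ is isomorphic to
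\begin{align*}
&\FF_p\{1,\lambda_2,\lambda_1\lambda_2\}\otimes\Lambda[\partial]
\ \oplus\ Q\{\partial\zeta,\partial\zeta\lambda_1,
              \partial\zeta\lambda_1\lambda_2\}
\ \oplus\ C(p^2\ZZ_p)\{\partial\lambda_1\}\\
&\oplus\ C'\{t^d\lambda_1,\ t^d\zeta\lambda_1,\ t^d\lambda_1\lambda_2,\
 t^d\zeta\lambda_1\lambda_2,\ t^{pd}\lambda_2,\
 t^{pd}\zeta\lambda_1\lambda_2 : 1\leq d\leq p-1\}\\
&\oplus\ C'\{t^{pd}\zeta\lambda_2 : 0\leq d\leq p-2\}
\ \oplus\ C'\{t^{pd}\lambda_1\lambda_2 : 2\leq d\leq p-1\}.
\end{align*}
The isomorphism can be chosen so that the $v_2$-Bockstein $\beta$ satisfies
\begin{align*}
\beta(f\,t^p\zeta\lambda_1\lambda_2)&=bf\,\partial\zeta,&
\beta(\lambda_2)&=g\,t^{p-1}\zeta\lambda_1,\\
\beta(f\,t\lambda_1\lambda_2)&=gf\,\partial\zeta\lambda_1,&
\beta(\lambda_1\lambda_2)&=b\,t^{p^2-p}\lambda_2
\end{align*}
for $f\in C'$, and vanishes on the other summands. Here $b$ is the indicator
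function of $p\ZZ_p^\times$, and $g$ is that of a clopen neighborhood of $0$ in
$p\ZZ_p$. There is an isomorphism of $\FF_p[v_2]$-modules
\[
\pi_*\TC(j_\zeta)/(p,v_1)\cong
\FF_p[v_2]\otimes(\ker\beta/\im\beta)\ \oplus\ \im\beta,
\]
where $v_2$ acts by zero on
$\im\beta\cong\Sigma^{-2}\overline Q\oplus\FF_p\oplus\Sigma^{2p-3}Q
\oplus\Sigma^{2p-1}\FF_p$.
\end{thm}

Lee and Levy describe $K_*(L_{K(1)}\SP)$ for $*\leq4p-6$
\cite[Theorem 1.5]{LL}. Modulo $(p,v_1)$, we obtain all degrees.

\begin{thm}\label{thm:K}
Let $p\geq7$. Then $\pi_*K(L_{K(1)}\SP)/(p,v_1)$ is the direct sum of
$\Sigma^{2p-3}\FF_p$ and a free $\FF_p[v_2]$-module. The free module has
\begin{itemize}
\item two generators in degree $1$;
\item one generator in each of the degrees $0$, $2p^2-4$, $2p^2+2p-3$, and in
each of the degrees $3,5,\dots,2p-3$;
\item countably infinitely many generators in each of the degrees $2p-2$ and
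$2p-1$, in each of the degrees $2pe-3$, $2pe-2$, $2pe-1$ for $2\leq e\leq p$,
and in every degree from $2p^2$ to $2p^2+2p-4$;
\end{itemize}
and no other generators. The map $K(\FF_p)\to K(j_\zeta)$ is nonzero on mod
$(p,v_1)$ homotopy in degree $2p-1$, so it is not null.
\end{thm}

Inverting $v_2$ gives $T(2)_*K(L_{K(1)}\SP)$ for
$T(2)=v_2^{-1}\SP/(p,v_1)$. It is shown in \cite{BHLS} that inverting $v_2$ is
an isomorphism in sufficiently large degrees. Theorem~\ref{thm:K} gives the
sharp bound: it is an isomorphism in degrees $\geq2p$, and is not surjective in
degree $2p-1$.

Both theorems rest on the following refinement of \eqref{eq:LL}. We index
differentials so that $d_s$ raises the exponent of $t$ by $s$.

\begin{thm}\label{thm:tate}
Let $p\geq7$ and $k\geq0$. The Tate spectral sequence for the circle action on
$\THH(j_{\zeta,k})/(p,v_1,v_2)$ has
$E_2=C'\otimes\Lambda[\zeta,\lambda_1,\lambda_2][t^{\pm1}]$. Its next
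differential is determined by $d_pt\doteq t^{p+1}\lambda_1$ and
$d_p\zeta=d_p\lambda_1=d_p\lambda_2=0$.

If $k\geq1$, then $\zeta,\lambda_1,\lambda_2$ are permanent cycles, and the only
further differential is determined by $d_{p^2}t^p\doteq t^{p^2+p}\lambda_2$. If
$k=0$, the further nonzero differentials are
\begin{align*}
d_{p^2-p}(t^{pi}\lambda_1)&\doteq t^{pi+p^2-p}\zeta\lambda_2
  &&\text{for all }i,\\
d_{p^2}(t^{pi}x)&\doteq t^{pi+p^2}x\lambda_2
  &&\text{for }x\in\{1,\zeta\lambda_1\}\text{ and }i\not\equiv0\bmod p,\\
d_{p^2+p}(t^{pi}\zeta)&\doteq t^{pi+p^2+p}\lambda_1\lambda_2
  &&\text{for }i\not\equiv0,-1\bmod p.
\end{align*}
\end{thm}

For the trivial action, $\lambda_1$ comes from $\TC(\ell_p)$ and is a permanent
cycle. So $\THH(j_\zeta)/(p,v_1)$ and $\THH(\ell_p^{B\ZZ})/(p,v_1)$ are
inequivalent as spectra with circle action, although their homotopy rings agree.
One sign of this was already known: the class $\lambda_1$ does not lift from
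$\TC(\ZZ_\zeta)/(p,v_1)$ to $\TC(j_\zeta)/(p,v_1)$ \cite[Section 7]{LL}.

The closest earlier result is \cite[Section 7]{BHLS}, which computes
$\pi_*\TC(j_{\zeta,k})/(p,v_1)$ for $p\geq7$ and $k\gg0$ by comparison with the
trivial action. The case of small $k$ is raised as a problem in the
introduction of that paper. Theorem~\ref{thm:TC} shows that the answer for $k=0$
is different. We also show that this is the only exception.

\begin{thm}\label{thm:k}
Let $p\geq7$ and $k\geq1$. Then $\pi_*\TC(j_{\zeta,k})/(p,v_1)$ is the free
$\FF_p[v_2]$-module on
\begin{align*}
&(\FF_p\{1,\partial\}\oplus Q\{\partial\zeta\})
   \otimes\Lambda[\lambda_1,\lambda_2]\\
&\oplus\ \Lambda[\zeta]\otimes
 C'\{t^d\lambda_1,\ t^d\lambda_1\lambda_2,\ t^{pd}\lambda_2,\
      t^{pd}\lambda_1\lambda_2 : 1\leq d\leq p-1\}.
\end{align*}
\end{thm}

We use \eqref{eq:LL} and the Segal conjecture for $j_{\zeta,k}$, both from
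\cite{LL}, as input. Several parts of the method are also borrowed. Working first
modulo $v_2$, where $\TP$ becomes $\THH^{tC_p}$ and the Segal conjecture forces
differentials, is the approach of Hahn--Raksit--Wilson \cite{HRW}, which builds
on \cite{BM,AR,LW}. Treating $\THH(j_{\zeta,k})$ as a family over $\ZZ_p$ that
the Frobenius rescales comes from \cite{LL,BHLS}. Our use of the transfer along
$\ell_p\to\ZZ_p$ is suggested by the localization sequences studied in
\cite{ARfrac}. What is new is the determination of the differentials and
Bocksteins that see the Adams operation. We need $p\geq7$ so that
$\SP/(p,v_1,v_2)$ is a ring spectrum. We do not treat smaller primes or the ring
structure of $\TC$.

\subsection*{Notations and conventions}
\begin{itemize}
\item We fix $p\geq7$ and $k\geq0$. The spectra $K$, $\THH$, $\TC$ and tensor
products are $p$-completed. We write $H_*$ for mod $p$ homology and $\TT$ for
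the circle group, and we use the description
$\TC=\fib(\varphi-\can\colon\TC^-\to\TP)$ of \cite{NS}. Its boundary map is
$\partial$.
\item We put $R=j_{\zeta,k}$, $A=\THH(R)$ and $D=\THH(\SP^{B\ZZ})$. Identifying
$p^k\ZZ$ with $\ZZ$ makes $R$ an $\SP^{B\ZZ}$-algebra with a map to $\ZZ_\zeta$.
\item We put $V=\SP/(p,v_1)$ and $W=V/v_2$. These are homotopy commutative and
associative ring spectra, the maps $V\to W\to\FF_p$ are ring maps, and the
Bockstein $\beta\colon W\to\Sigma^{2p^2-1}V\to\Sigma^{2p^2-1}W$ is a derivation
(see \cite[Section 2]{ell}). We write $h$ for the induced maps to $H_*$.
\item The Connes operator is $\sigma$. We write $x\doteq y$ if $x$ and $y$ differ
by a unit of $C$.
\end{itemize}

\section{Tools and recollections}

In this section we fix our conventions on spectral sequences and state the known
results that we rely on.

\subsection{Filtrations and spectral sequences}\label{sec:ss}
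For a spectrum $X$ with $\TT$-action and $i\in\ZZ$, let
$F^iX=(S^{-i\CC}\otimes X)^{h\TT}$. Then $F^0X=X^{h\TT}$, the colimit of the
$F^iX$ is $X^{t\TT}$, and $\gr^iX=\Sigma^{-2i}X$. The resulting Tate spectral
sequence has $E_1=\pi_*X[t^{\pm1}]$ and $d_1=t\sigma$. We say that $t^ix$ lies in
\emph{filtration} $i$ and \emph{row} $|x|$. Thus $d_s$ raises the row by $2s-1$.

The \emph{leading term} of a class in $\pi_*F^i$ or $\pi_*(F^i/F^l)$ is its image
in $\pi_*\gr^i$. A differential $d_sx=y$ means that $x$ is the leading term of a
class in $\pi_*(F^i/F^{i+s})$ whose boundary in $\pi_*\gr^{i+s}$ is $y$. The
homotopy fixed point spectral sequence is obtained by restricting to $i\geq0$. It
has the same cycles, and its boundaries are those with source in nonnegative
filtration.

We have $F^iX/F^{i+l}X=F^i(X^{S(l\CC)})$. So for $X=V\otimes A$ and fixed $l$,
the groups $\pi_*(F^i/F^{i+l})$ form a graded commutative ring. The boundary maps
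$F^i/F^{i+s}\to\Sigma F^{i+s}/F^{i+l}$ are linear over this ring.

\subsection{Cochains on the circle}
\begin{rec}[{\cite[Sections 4 and 5]{LL}, \cite[Section 3]{BHLS}}]\label{rec:D}
We have $H_*D=C\otimes\Lambda[\zeta]$, and $\iota:=\sigma\zeta$ is the reduction
map $\ZZ_p\to\FF_p$, up to sign. The idempotents of $C$ give $\TT$-equivariant
product decompositions of $D$. The factor over $\ZZ_p^\times$ is induced from the
trivial group, since $\sigma\zeta$ is a unit there.

The $p$-fold cover of the circle gives an $\SP^{B\ZZ}$-algebra map
$\psi_p\colon D\to D$, which is $C_p$-equivariant for the trivial action on the
target. It sends $f\in C$ to $a\mapsto f(pa)$, and identifies the target with the
factor of $D$ over $p\ZZ_p$. Thus $\psi_p^{tC_p}$ is an equivalence.

The composite $\psi_p^{tC_p}\circ\varphi$ is the canonical map from $D$ to its
Tate construction for the trivial action. Indeed, both maps are equivariant
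$\EE_\infty$-maps, so it is enough to compare them on $\SP^{B\ZZ}$. There the
first is the Tate-valued Frobenius, which is the canonical map because
$\SP^{B\ZZ}$ is a finite limit of copies of $\SP$. In particular
$\varphi(f)=\phi f$ for $f\in C$.
\end{rec}

It follows that the spectral sequences for $V\otimes A$ and $W\otimes A$, and
their abutments, are $C$-linear. Passing to the stalk of a $C$-module at
$a\in\ZZ_p$ is exact, and an element that vanishes at $a$ vanishes near $a$. To
work \emph{over} a clopen set is to pass to the corresponding factor.

\begin{lem}\label{lem:functions}
\begin{enumerate}
\item The map $C\to C'$, $f\mapsto\phi f-f|_{p\ZZ_p}$, has the constants as its
kernel. Evaluation at $0$ identifies its cokernel with $\FF_p$.
\item The map $\phi-1\colon C'\to C'$ is injective. Every element of $Q$ has
representatives supported in any given neighborhood of $0$.
\item The map $C(p\ZZ_p^\times)\to Q$ has image $\overline Q$, and its kernel
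consists of the constants.
\end{enumerate}
\end{lem}
\begin{proof}
If $f(a)=f(pa)$ for all $a$, then $f$ is constant by continuity at $0$. If
$f'\in C'$ vanishes at $0$, then it is the image of the finite sum
$f(a)=\sum_{i\geq1}f'(p^ia)$. This proves (1) and the injectivity in (2). The rest
of (2) holds because $f=\phi f$ in $Q$. A function in $C'$ that vanishes at $0$ is
a finite sum of functions $\phi^if_i$ with $f_i\in C(p\ZZ_p^\times)$. Finally, for
$f\in C'$, the function $\phi f-f$ is supported on $p\ZZ_p^\times$ exactly when
$f$ is constant on $p\ZZ_p$.
\end{proof}

\subsection{Known computations}
\begin{rec}[{\cite{AR}}]\label{rec:AR}
We have $V_*\THH(\ell_p)=\Lambda[\lambda_1,\lambda_2]\otimes\FF_p[\mu]$. The
classes $\lambda_1$ and $\lambda_2$ are traces of classes in $V_*K(\ell_p)$. The
$\FF_p[v_2]$-module $V_*\TC(\ell_p)$ is free, and $\partial(1)$ is one of its
generators.
\end{rec}

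\begin{rec}[{\cite[Theorem 1.1 and Sections 4, 6, 8]{LL}}]\label{rec:LL}
\begin{enumerate}
\item The ring $V_*A$ is
$C\otimes\Lambda[\zeta,\lambda_1,\lambda_2]\otimes\FF_p[\mu]$.
\item The map $V_*A\to V_*\THH(\ell_p)$ is the quotient by $\zeta$ and the
functions vanishing at $0$. By counting dimensions, the map to
$V_*\THH(\ell_p)^{hp^k\ZZ}$ is then the projection to the stalk at $0$.
\item For $k\geq1$, the map $V_*\THH(j_\zeta)\to V_*A$ kills $\zeta$ and restricts
functions to $p^k\ZZ_p\cong\ZZ_p$.
\item The Frobenius induces an isomorphism $V_*A[\mu^{-1}]\cong V_*A^{tC_p}$.
\end{enumerate}
\end{rec}

\begin{rec}[{B\"okstedt; see \cite[Theorem 5.12]{AnR}}]\label{rec:Bok}
We have
\[
H_*\THH(\ZZ_p)=H_*\ZZ_p\otimes\Lambda[\sigma\bar\xi_1]
\otimes\FF_p[\sigma\bar\tau_1],\qquad
H_*\ZZ_p=\FF_p[\bar\xi_1,\bar\xi_2,\dots]\otimes
\Lambda[\bar\tau_1,\bar\tau_2,\dots].
\]
The ring $H_*\ell_p$ is the subring of $H_*\ZZ_p$ obtained by omitting
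$\bar\tau_1$. In $H_*\THH(\FF_p)$ we have $\sigma\bar\xi_1=0$ and
$\sigma\bar\tau_i\doteq(\sigma\bar\tau_0)^{p^i}$. The class $\sigma\bar\tau_0$ is
the Hurewicz image of a generator of $\pi_2\THH(\FF_p)$, and $\varphi$ sends this
generator to a unit \cite[Corollary IV.4.13]{NS}.
\end{rec}

\section{The circle action on $\THH(j_{\zeta,k})$}

In this section we prove Theorem~\ref{thm:tate}. The difference between $k=0$ and
$k\geq1$ enters through a single constant, the constant $c$ of
Lemma~\ref{lem:gens}.

\subsection{Generators}
Since $V\otimes R\simeq\FF_p^{B\ZZ}$, there is a unique class
$\epsilon\in W_{2p^2-1}R$ with $\beta\epsilon=1$. For every $R$-algebra $X$ we
then have $W_*X=V_*X\otimes\Lambda[\epsilon]$ and $V_*X=\ker\beta$. There is also
a unique class $w\in V_{2p-2}(R/\SP)$ with boundary $\alpha_1\in\pi_{2p-3}V$. The
map $\sigma\colon\Sigma R\to A$ factors through $\Sigma(R/\SP)$, and we set
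\[
\lambda_1=\sigma w\in V_{2p-1}A,\qquad \mu=\sigma\epsilon\in V_{2p^2}A.
\]
Up to sign, these are the classes $\sigma^2\alpha_1$ and $\sigma^2v_2$. By
\cite[Appendix A]{HW}, the classes $\alpha_1$ and $v_2$ lift to
$\pi_*F^1(V\otimes A)$ with leading terms $\pm t\lambda_1$ and $\pm t\mu$. Note
that $\sigma\lambda_1=\sigma\mu=0$.

\begin{lem}\label{lem:gens}
Up to nonzero scalars, the images of $h(\epsilon)$ and $h(w)$ in
$H_*\ZZ_\zeta=H_*\ZZ_p\otimes\Lambda[\zeta]$ are $\bar\tau_2$ and
$\bar\xi_1+c\,\zeta\bar\tau_1$, where $c\neq0$ if and only if $k=0$. The classes
$\lambda_1$ and $\mu$ can serve as the generators in
Recollection~\ref{rec:LL}.
\end{lem}
\begin{proof}
Since $\beta\epsilon=1$, the image of $\epsilon$ in $W_*\FF_p=H_*W$ is nonzero.
This group injects into $H_*\FF_p$, so $h(\epsilon)$ is nonzero in
$H_{2p^2-1}\ell_p=\FF_p\{\bar\tau_2\}$. There is no term divisible by $\zeta$,
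because $H_{2p^2}\ZZ_p=0$.

The spectrum $\ell_p/\SP$ is $(2p-2)$-connective, so $h(w)$ is nonzero in
$H_{2p-2}\ell_p=\FF_p\{\bar\xi_1\}$. This gives the stated form, and shows that
$h(w)$ generates $H_{2p-2}R=\FF_p$. The generator of $p^k\ZZ$ acts on
$H_{2p-2}(\ell_p;\ZZ_p)=\ZZ_p$ as it does on $v_1$, namely by
$(1+p)^{(p-1)p^k}$. Hence $H_{2p-3}(R;\ZZ_p)=\ZZ/p^{k+1}$, and the homology
Bockstein of $h(w)$ is nonzero exactly when $k=0$. The group
$H_{2p-3}R=\FF_p\{\zeta\bar\xi_1\}$ injects into $H_*\ZZ_\zeta$, where the
Bockstein of $\bar\xi_1+c\zeta\bar\tau_1$ is $\pm c\zeta\bar\xi_1$. This proves
the claim about $c$.

The images of $h(\mu)$ and $h(\lambda_1)$ in $H_*\THH(\ZZ_p)\otimes H_*D$ are now
$\sigma\bar\tau_2$ and
$\sigma\bar\xi_1+c\,\iota\bar\tau_1-c\,\zeta\sigma\bar\tau_1$, up to scalars.
These are nonzero in every stalk. So $\mu$ and $\lambda_1$ generate the rank one
$C$-modules $V_{2p^2}A$ and $V_{2p-1}A$.
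\end{proof}

\subsection{Reduction modulo $v_2$}
Put $N=W_*\TC^-(R)$ and $P=W_*\TP(R)=W_*(A^{tC_p})^{h\TT}$. For $X=A$ or
$A^{tC_p}$, consider the ring map
\[
\theta\colon W_*X^{h\TT}\to W_*X\to W_*X/(\epsilon)=V_*X.
\]

\begin{lem}\label{lem:theta}
\begin{enumerate}
\item The map $\theta\colon P\to V_*A^{tC_p}$ is an isomorphism. Hence there is a
ring isomorphism $V_*A[\mu^{-1}]\to P$, written $x\mapsto[x]$, with
$\theta[x]=\varphi(x)$.
\item For $z\in N$, $f\in C$ and $x\in V_*A[\mu^{-1}]$, we have
\[
\varphi(z)=[\theta z],\quad [fx]=\phi(f)[x],\quad
\theta\beta z=-\sigma(\theta z)/\mu,\quad \beta[x]=-[\sigma x/\mu].
\]
\item The Tate spectral sequence for $W\otimes A$ has
$E_2=C'\otimes\Lambda[\zeta,\lambda_1,\lambda_2][t^{\pm1}]$. The homotopy fixed
point spectral sequence has the same $E_2$-page in positive filtration. In
filtration $0$, reduction modulo $\epsilon$ identifies its $E_2$-page with
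$\{x\in V_*A:\sigma x\in(\mu)\}$.
\end{enumerate}
\end{lem}
\begin{proof}
For $x,y\in V_*X$ we have
$\sigma(x+\epsilon y)=\sigma x+\mu y-\epsilon\sigma y$, and $\mu$ is not a zero
divisor. So the $\sigma$-cycles are the elements $x-\epsilon\,\sigma x/\mu$ with
$\sigma x\in(\mu)$, and the $\sigma$-homology of $W_*X$ is that of $V_*X/\mu$.

For $X=A^{tC_p}$ this homology vanishes, so the homotopy fixed point spectral
sequence is concentrated in filtration $0$ at $E_2$. This gives (1). Part (2)
follows from the naturality of $\theta$, Recollection~\ref{rec:D}, and
$\beta(x+\epsilon y)=y$. In $V_*A/\mu$ we have $\sigma\zeta=\iota$, and
$\sigma\lambda_i=0$ for degree reasons. This gives (3).
\end{proof}

The Tate $E_2$-page has finitely many rows. So these spectral sequences converge
strongly, with finite filtrations in each degree, and may be computed stalk by
stalk. The lowest row is row $-1$, which consists of the multiples of $\zeta$ by
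$C'[t^{\pm1}]$.

\begin{lem}\label{lem:bottom}
The class $[\zeta\mu]$ is detected in row $-1$ at every point of $p\ZZ_p$. The
class $[\lambda_1]$ is detected in row $-1$ at every point of $p\ZZ_p$ if $k=0$,
and at no point if $k\geq1$.
\end{lem}
\begin{proof}
Let $\mathcal H=\FF_p\otimes D$. The equivariant map
$W\otimes A\to\FF_p\otimes\THH(\FF_p)\otimes D\to\mathcal H$ is the truncation to
degrees $\leq0$. Hence a class of odd degree in $P$ is detected in row $-1$ at a
point exactly when its image in $\pi_*\mathcal H^{t\TT}$ is nonzero there. We may
test this in $\pi_*\mathcal H^{tC_p}$, because restriction from $\TT$ to $C_p$ is
injective on mod $p$ Tate cohomology and no differential hits the lowest row.

The map $\psi_p$ identifies $\pi_*\mathcal H^{tC_p}$ with
$\pi_*\FF_p^{tC_p}\otimes H_*D$, matching the stalk at $pa$ with the stalk at
$a$. By Recollection~\ref{rec:D}, the map $H_*A\to\pi_*\mathcal H^{tC_p}$ induced
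by $\varphi$ becomes the composite
\[
H_*A\to H_*\THH(\ZZ_p)\otimes H_*D
\xrightarrow{\Phi\otimes1}\pi_*\FF_p^{tC_p}\otimes H_*D,
\]
where $\Phi$ is induced by the Frobenius of $\THH(\FF_p)$. By
Recollection~\ref{rec:Bok}, $\Phi(\sigma\bar\xi_1)=0$ and
$\Phi(\sigma\bar\tau_i)$ is a unit. Therefore
$\sigma(\zeta\bar\tau_i)=\iota\bar\tau_i-\zeta\sigma\bar\tau_i$ has nonzero image
in every stalk.

By the description of the $\sigma$-cycles above, the images of $[\zeta\mu]$ and
$[\lambda_1]$ in $W_*A^{tC_p}$ are $-\varphi\sigma(\zeta\epsilon)$ and
$\varphi\sigma w$. By Lemma~\ref{lem:gens}, their images in
$\pi_*\mathcal H^{tC_p}$ are those of $\sigma(\zeta\bar\tau_2)$ and
$c\,\sigma(\zeta\bar\tau_1)$, up to nonzero scalars.
\end{proof}

\subsection{The spectral sequence}
\begin{proof}[Proof of Theorem~\ref{thm:tate}]
We work in the stalk at a point of $p\ZZ_p$. By Lemma~\ref{lem:theta}, the
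dimension of the abutment is as follows, and is zero in the remaining degrees.
\[
\begin{array}{c|cccccc}
n\bmod 2p^2&-2&-1&0&2p-3&2p-2&2p-1\\\hline
\dim P_n&1&2&1&1&2&1
\end{array}
\]

No two rows of $E_2$ differ by an odd number between $3$ and $2p-3$, so
$E_2=E_p$. The value of $d_pt$ comes from the sphere, as in \cite{AR}. Since
$P^1t=t^p$, the class $t$ lifts to $(F^1/F^p)(V)$ with boundary $\alpha_1t^p$ in
$(F^p/F^{p+2})(V)$, up to a scalar. Here we use that $\pi_{2p-1}V=0$. In
$V\otimes A$ the class $\alpha_1$ has leading term $\pm t\lambda_1$. After
rescaling $\lambda_1$, we get $d_pt=t^{p+1}\lambda_1$, for $V\otimes A$ as well as
for $W\otimes A$.

We have $d_p\lambda_1=0$ for degree reasons. Write
$d_p\zeta=c_1t^p\lambda_1\zeta$ and $d_p\lambda_2=c_2t^p\lambda_1\lambda_2$. The
monomials of total degree $2p-2$ are
\[
t^{1-p},\qquad \zeta\lambda_1,\qquad t^{p^2-p}\zeta\lambda_2,\qquad
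t^{p^2}\lambda_1\lambda_2 .
\]
The first supports a nonzero $d_p$. The others are nonzero on $E_{p+1}$ only if
$c_1=0$, $c_1+c_2=0$ and $c_2=0$, respectively. Since $\dim P_{2p-2}=2$, two of
these conditions hold. Thus $c_1=c_2=0$, and
$E_{p+1}=\Lambda[\zeta,\lambda_1,\lambda_2][t^{\pm p}]$.

All later differentials have length divisible by $p$. Comparing rows leaves only
the following possibilities, where we omit powers of $t^p$:
\[
d_{p^2-p}\colon\lambda_1\mapsto\zeta\lambda_2,\qquad
d_{p^2}\colon x\mapsto x\lambda_2\ \ (x\in\Lambda[\zeta,\lambda_1]),\qquad
d_{p^2+p}\colon\zeta\mapsto\lambda_1\lambda_2 .
\]
In particular $\lambda_2$ is a permanent cycle. Since $P_{-2p}=0$, we have
$d_{p^2}t^p\doteq t^{p^2+p}\lambda_2$. The classes $t^{\pm p^2}$ are permanent
cycles, and $t^{-p^2}$ detects $[\mu]$. By Lemma~\ref{lem:bottom},
$t^{-p^2}\zeta$ is a permanent cycle, and hence so is $\zeta$.

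The monomials of degree $2p-1$ on $E_{p+1}$ are $t^{-p}\zeta$, $\lambda_1$ and the
boundary $t^{p^2-p}\lambda_2$. If $k\geq1$, then Lemma~\ref{lem:bottom} shows that
$[\lambda_1]$ is detected by $\lambda_1$. So $\lambda_1$ is a permanent cycle, and
the Leibniz rule finishes the proof.

If $k=0$, then Lemma~\ref{lem:bottom} shows that $t^{-p}\zeta$ is a permanent
cycle. The Leibniz rule gives
$0=d_{p^2}(t^{-p}\cdot\zeta)\doteq t^{p^2-p}\zeta\lambda_2$ on $E_{p^2}$. So this
class is hit earlier, which forces
$d_{p^2-p}\lambda_1\doteq t^{p^2-p}\zeta\lambda_2$. This differential is
$t^{\pm p}$-linear. By the table, $t^{pi}\zeta\lambda_1\lambda_2$ is hit exactly
when $p\nmid i$, which determines $d_{p^2}(t^{pi}\zeta\lambda_1)$. We have seen
that $t^{pi}\zeta$ is a permanent cycle for $i\equiv0,-1$. For other $i$, the table
shows that it supports a differential, and only $d_{p^2+p}$ remains.
\end{proof}

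\section{The $\TC$ of $j_{\zeta,k}$ modulo $(p,v_1,v_2)$}

We now compute the kernel and cokernel of $\varphi-\can\colon N\to P$. Let
$N^+\subset N$ and $P^+\subset P$ consist of the classes of positive filtration.
By Lemma~\ref{lem:theta}, $N^+=\ker\theta=\ker\varphi$. Put
\[
\Xi=N^+\cap\ker(\can),\qquad I=\theta(N)\subset V_*A.
\]

\begin{lem}\label{lem:N}
The $C'$-module $\Xi$ is free on classes detected by
\[
t^d\lambda_1\cdot\{1,\zeta,\lambda_2,\zeta\lambda_2\},\qquad
t^{pd}\lambda_2\cdot\{1,\zeta,\lambda_1,\zeta\lambda_1\}
\qquad(1\leq d\leq p-1),
\]
where $t^{p^2-p}\zeta\lambda_2$ and $t^p\lambda_1\lambda_2$ are omitted if $k=0$.
Moreover,
\[
I=(\mu)\oplus C\{1,\lambda_2,\lambda_1\lambda_2\}\oplus
C'\{\zeta\}\otimes\Lambda[\lambda_1,\lambda_2]\oplus
\begin{cases}C\{\lambda_1\}&k\geq1,\\
C(\ZZ_p^\times)\{\lambda_1\}&k=0.\end{cases}
\]
\end{lem}
\begin{proof}
For each $i\geq0$, the map $\can$ is surjective on classes of filtration
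$\geq i$. So the associated graded of $\Xi$ is spanned by the classes of positive
filtration that are hit from negative filtration. We read these off from
Theorem~\ref{thm:tate}.

The group $I$ consists of the permanent cycles in filtration $0$. The elements of
$(\mu)$ correspond to the Tate boundaries $\sigma(\epsilon y)$, so they are
permanent cycles. Over $\ZZ_p^\times$, the $E_2$-page is
$(\mu)\oplus C(\ZZ_p^\times)\otimes\Lambda[\lambda_1,\lambda_2]$, and is
concentrated in filtration $0$. Over $p\ZZ_p$, we again use
Theorem~\ref{thm:tate}.
\end{proof}

On $N^+$, the map $\varphi-\can$ is a surjection onto $P^+$ with kernel $\Xi$. For
$x=\theta z\in I$, let $\langle x\rangle$ be the class of $\can(z)$ in $P/P^+$.
Define
\[
\Delta\colon I\to P/P^+,\qquad\Delta(x)=[x]-\langle x\rangle .
\]
Then $\varphi-\can$ and $\Delta$ have the same cokernel, and there is an exact
sequence
\begin{equation}\label{eq:ker}
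0\to\Xi\to\ker(\varphi-\can)\xrightarrow{\theta}\ker\Delta\to0 .
\end{equation}

\begin{lem}\label{lem:normal}
The generator $\lambda_2$ can be chosen so that the following hold, where $m$ runs
over the eight monomials in $\Lambda[\zeta,\lambda_1,\lambda_2]$.
\begin{enumerate}
\item $P^+$ is spanned over $C'$ by the classes $[\mu^im]$ with $i<0$, together
with $[\zeta\lambda_2]$ if $k=0$.
\item Unless $k=0$ and $m\in\{\lambda_1,\zeta\lambda_2\}$, there is a class
$\hat m\doteq m$ with $\Delta(f\hat m)=(\phi f-f|_{p\ZZ_p})[\hat m]$ whenever
$fm\in I$. We can take $\hat1=1$ and $\hat\lambda_2=\lambda_2$.
\end{enumerate}
\end{lem}
\begin{proof}
The graded pieces of $P_{2p^2-1}$ are generated by $t^{-p^2}\zeta$ and
$\lambda_2$, and the first detects $[\zeta\mu]$. By adding a $C$-multiple of
$\zeta\mu$ to $\lambda_2$, we arrange that $[\lambda_2]$ is detected in filtration
$0$ at every point. If $k\geq1$, each $[m]$ is then detected by $m$ up to a unit,
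by multiplicativity.

Suppose that $k=0$. The classes $[\lambda_1]$, $[\zeta\lambda_2]$ and
$[\zeta\lambda_1\lambda_2]$ generate modules of rank one. By
Theorem~\ref{thm:tate}, they are detected by $t^{-p}\zeta$,
$t^p\lambda_1\lambda_2$ and $\zeta\lambda_1\lambda_2$. The module
$P_{2p^2+2p-2}$ has basis $[\zeta\lambda_1\mu]$, $[\lambda_1\lambda_2]$, and its
graded pieces are generated by $t^{-p^2}\zeta\lambda_1$ and $\lambda_1\lambda_2$.
The product $[\lambda_1][\lambda_2]$ has filtration at least $-p$. So it is
detected by $\lambda_1\lambda_2$, and $[\zeta\lambda_1]$ is detected by
$\zeta\lambda_1$. Since $[\mu]$ is detected by $t^{-p^2}$, this proves (1) for all
$k$.

For $m$ as in (2), we have shown that $\langle m\rangle=e_m[m]$ over $p\ZZ_p$, for
a unit $e_m\in C'$. We claim that $e_m(0)=1$.

If $m\in\Lambda[\lambda_1,\lambda_2]$, we map to $\ell_p$. There $m$ comes from
$\TC(\ell_p)$, so $\langle m\rangle=[m]$. This class is nonzero, because the
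differentials on $t$ and $t^p$ leave
$E_\infty=\Lambda[\lambda_1,\lambda_2][t^{\pm p^2}]$ in the Tate spectral sequence
for $W\otimes\THH(\ell_p)$.

If $m=\zeta m'$, we use that the stalk at $0$ of our spectral sequence is the
spectral sequence of $W\otimes\THH(\ell_p)^{hp^k\ZZ}$. There $m$ is the image of
$m'$ under the boundary map $\Sigma^{-1}\THH(\ell_p)\to\THH(\ell_p)^{hp^k\ZZ}$. So
it comes from $\TC(\ell_p)^{hp^k\ZZ}$, and again $\langle m\rangle=[m]$.

By the claim, $u(a)=\prod_{i\geq1}e_m(p^ia)$ is a finite product and defines a
unit of $C$. It satisfies $\phi u=e_mu$ on $p\ZZ_p$, so $\hat m=um$ has the
required property. Finally, we replace $\lambda_2$ by $\hat\lambda_2$.
\end{proof}

We fix this choice of $\lambda_2$ from now on.

\begin{prop}\label{prop:W}
The graded vector space $W_*\TC(R)$ is the one displayed first in
Theorem~\ref{thm:TC} if $k=0$, and the one displayed in Theorem~\ref{thm:k} if
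$k\geq1$.
\end{prop}
\begin{proof}
On the ideal $(\mu)$ we have $\langle x\rangle=0$. So $\Delta$ maps this ideal
isomorphically onto the span of the $[\mu^im]$ with $i>0$. By Lemmas~\ref{lem:N}
and~\ref{lem:normal}, the rest of $\Delta$ is a direct sum of one map for each
monomial $m$. Using Lemma~\ref{lem:functions}, we find the following, where the
last two lines take precedence when $k=0$.
\[
\begin{array}{l|c|c|c}
m&\text{map}&\text{kernel}&\text{cokernel}\\\hline
\text{not divisible by }\zeta&\phi-1\colon C\to C'&\FF_p&\FF_p\\
\text{divisible by }\zeta&\phi-1\colon C'\to C'&0&Q\\
\lambda_1\quad(k=0)&\phi\colon C(\ZZ_p^\times)\to C'&0&C(p^2\ZZ_p)\\
\zeta\lambda_2\quad(k=0)&C'\to0&C'&0
\end{array}
\]
We label the kernel classes by $m$ and the images of the cokernel classes under
$\partial$ by $\partial m$. By \eqref{eq:ker}, it only remains to add $\Xi$.
\end{proof}

\section{The $v_2$-Bockstein}

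In this section we prove Theorems~\ref{thm:TC} and~\ref{thm:k}. We first reduce
them to the computation of $\beta$ in a short range of degrees.

\begin{lem}\label{lem:structure}
There is an isomorphism
$V_*\TC(R)\cong\FF_p[v_2]\otimes(\ker\beta/\im\beta)\oplus\im\beta$ of
$\FF_p[v_2]$-modules. The map $\beta$ vanishes on $W_n\TC(R)$ for $n<2p^2-3$.
\end{lem}
\begin{proof}
The spectrum $\TC(R)$ is bounded below because $A$ is. By
Proposition~\ref{prop:W}, $W_*\TC(R)$ lies in degrees from $-2$ to $2p^2+2p-2$.
Hence $V_*\TC(R)$ vanishes below degree $-2$, and the kernel of $v_2$ lies in
degrees $\leq2p-1$. In those degrees $V_*\TC(R)=W_*\TC(R)$. So the kernel of $v_2$
is $\im\beta$, and it contains no nonzero multiple of $v_2$. The quotient by it is
torsion free and bounded below, hence free, and its reduction modulo $v_2$ is
$\ker\beta/\im\beta$.
\end{proof}

\begin{lem}\label{lem:easy}
We have $\sigma\lambda_2=0$, so $\sigma$ vanishes on $V_*A$ over $p\ZZ_p$. The map
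$\beta$ vanishes on the image of $\partial$ and on $W_{2p^2-2}\TC(R)$.
\end{lem}
\begin{proof}
Choose $z\in W_{2p^2-1}\TC(R)$ with $\theta z=\lambda_2$. The function
$\theta\beta z=-\sigma\lambda_2/\mu$ lies in $\ker\Delta$, so it is constant. It
vanishes at $0$ because $\sigma\lambda_2=0$ in $V_*\THH(\ell_p)$.

The cokernel of $\Delta$ is spanned by classes $[fm]$ with $f\in C'$, and
$\beta[fm]=-[\sigma(fm)/\mu]=0$. Finally, $W_{-1}\TC(R)=\FF_p\{\partial\}$ injects
into $W_*\TC(\ell_p)$, where $\beta=0$ by Recollection~\ref{rec:AR}.
\end{proof}

It remains to treat $\lambda_2$, $\lambda_1\lambda_2$, and the summands of $\Xi$
generated by $t^d\lambda_1\lambda_2$, $t^d\zeta\lambda_1\lambda_2$ for
$1\leq d\leq p-1$ and by $t^p\zeta\lambda_1\lambda_2$. In the degree of each of
these summands, $\Xi$ has rank one.

\subsection{Some differentials modulo $(p,v_1)$}
Throughout this subsection we work over $p\ZZ_p$. Consider the Tate spectral
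sequence for $V\otimes A$. We have $d_1=0$ by Lemma~\ref{lem:easy}. Then
$E_1=E_p$, by inspection of rows and because $t\mu$ is a permanent cycle. We have
$d_pt=t^{p+1}\lambda_1$, $d_p\mu=-t^p\lambda_1\mu$ and $d_p\lambda_1=0$.
Comparison with Theorem~\ref{thm:tate} gives $d_p\zeta=0$ and
\begin{equation}\label{eq:g}
d_p\lambda_2=-g\,t^p\zeta\lambda_1\mu
\end{equation}
for some $g\in C'$. Thus $\lambda:=\lambda_2+g\zeta\mu$ is a $d_p$-cycle.

Put $r=p^2-p$. For $p<s\leq r+1$, the differential $d_s$ sends $t^{\pm p}$,
$\zeta$ and $\lambda$ to empty rows. So these classes lift to the ring
$\bigoplus_i\pi_*(F^i/F^{i+r+2})$, and we fix lifts with the same names. Likewise
$\lambda_1$ lifts to $F^0/F^r$. Its boundary lies in
$\pi_{2p-2}(F^r/F^{r+2})$, which is free over $C'$ on $t^r\zeta\lambda$ and
$t^{r+1}\mu$. Let $b\in C'$ be the coefficient of $t^{r+1}\mu$ in this boundary.

Now multiply by $t^{pi}\zeta$ and $t^{pi}\lambda$, as in Section~\ref{sec:ss}.
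Since $\zeta^2=\lambda^2=0$, we obtain classes in $\pi_*(F^{pi}/F^{pi+r+1})$ with
the following leading terms and boundaries in $\gr^{pi+r+1}$:
\begin{equation}\label{eq:b}
t^{pi}\zeta\lambda_1\mapsto\pm b\,t^{pi+r+1}\mu\zeta,\qquad
t^{pi}\lambda_1\lambda\mapsto\pm b\,t^{pi+r+1}\mu\lambda .
\end{equation}
The functions $b$ and $g$ of Theorem~\ref{thm:TC} will be unit multiples of these
two. The next two lemmas turn such differentials into Bocksteins.

\begin{lem}\label{lem:cross}
Let $i<0<d$, and suppose that $\Xi_n$ has rank one. Let
$\tilde x\in\pi_{n+1}(F^i/F^d)(V\otimes A)$ have boundary $t^dy$ in $\gr^d$.
Suppose that its leading term is not a permanent cycle for $W\otimes A$ at any
point of $p\ZZ_p$. Then $\Xi_n$ has a generator $z$ with the following property:
for $f\in C'$, every lift of $fz$ to $W_n\TC(R)$ has Bockstein
$\pm\partial[fy/\mu]$ if $d=1$, and Bockstein $0$ if $d>1$.
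\end{lem}
\begin{proof}
Let $\tilde y\in\pi_nF^d(V\otimes A)$ be the boundary of $\tilde x$, and let $z$ be
its image in $N$. Then $\can\tilde y=0$, so $z\in\Xi$. If $z$ vanished at a point,
the image of $\tilde x$ in $(F^i/F^0)(W\otimes A)$ would lift to $F^i$ there,
contrary to assumption. So $z$ is a generator.

The lift of $v_2$ to $F^1$ has leading term $\pm t\mu$. Multiplication by it is
therefore an equivalence
$\Sigma^{2p^2-2}F^l(V\otimes A^{tC_p})\to F^{l+1}(V\otimes A^{tC_p})$ for all $l$.
Hence
\[
(\varphi-\can)(f\tilde y)=\varphi(f\tilde y)=v_2^dy'
\]
for a class $y'\in V_*\TP(R)$ whose image in $P$ is $\pm[fy/\mu^d]$. Now
$W\otimes\TC(R)$ is the pullback of
\[
V\otimes\TC^-(R)\xrightarrow{\varphi-\can}V\otimes\TP(R)
\xleftarrow{v_2}\Sigma^{2p^2-2}V\otimes\TP(R).
\]
The pair $(f\tilde y,v_2^{d-1}y')$ gives a lift of $fz$ whose Bockstein is the
reduction of $\pm\partial(v_2^{d-1}y')$. By Lemma~\ref{lem:easy}, all lifts have
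the same Bockstein.
\end{proof}

\begin{lem}\label{lem:boundary}
Let $z\in\pi_*F^i(W\otimes A)$ have leading term $t^ix$ with $x\in V_*A$. Suppose
that $t^ix$ lifts to $\tilde x\in\pi_*(F^i/F^l)(V\otimes A)$ with boundary
$t^l\mu y$, where $l\geq i+2$. Assume that $|x|=2p^2+2p-2$, or that $|x|=2p^2-1$
and $l=i+p$. Then $\beta z$ lifts to $F^{l-1}$ with leading term $\pm t^{l-1}y$.
\end{lem}
\begin{proof}
Since $\sigma(\epsilon y)=\mu y$, the class $\tilde x-t^{l-1}\epsilon y$ lifts to a
class $z'\in\pi_*(F^i/F^{l+1})(W\otimes A)$. The difference $z-z'$ comes from
$F^{i+1}/F^{l+1}$. Whenever it comes from $F^e/F^{l+1}$ with $i<e<l$, its leading
term is a $d_1$-cycle. If this cycle is a $d_1$-boundary, the difference also comes
from $F^{e+1}/F^{l+1}$. So the obstructions to its vanishing in $F^i/F^l$ lie on
the $E_2$-page, in rows above $|x|$ and of the same parity.

In the first case there are no such rows. In the second case there is only the row
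of $\zeta\lambda_1\lambda_2$, which occurs in the last filtration $l-1$. In both
cases, the image of $z-z'$ in $F^i/F^l$ comes from $V\otimes A$. Therefore
$\beta z=\beta z'=\pm t^{l-1}y$ in $F^i/F^l$, which proves the lemma.
\end{proof}

\subsection{The four Bocksteins}
\begin{prop}\label{prop:beta}
For suitable generators of $\Xi$, and all $f\in C'$, we have
\begin{align*}
\beta(f\,t^p\zeta\lambda_1\lambda_2)&=bf\,\partial\zeta,&
\beta(\lambda_2)&=g\,t^{p-1}\zeta\lambda_1,\\
\beta(f\,t\lambda_1\lambda_2)&=gf\,\partial\zeta\lambda_1,&
\beta(\lambda_1\lambda_2)&=b\,t^{p^2-p}\lambda_2,
\end{align*}
and $\beta$ vanishes on the other summands of $W_*\TC(R)$. If $k\geq1$, we may take
$b=g=0$. If $k=0$, the support of $b$ is $p\ZZ_p^\times$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:cross} to the differentials
$d_p(t^{d-p}\lambda)\doteq t^d\lambda_1\lambda$ and
$d_p(t^{d-p}\zeta\lambda)\doteq t^d\zeta\lambda_1\lambda_2$, for
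$1\leq d\leq p-1$. The Bockstein vanishes for $d>1$. For $d=1$, recall that
$\partial$ kills $P^+$. By Lemma~\ref{lem:normal}(1),
\[
\partial[f\zeta\lambda_1\lambda_2/\mu]=0,\qquad
\partial[f\lambda_1\lambda/\mu]=\pm\partial[fg\,\zeta\lambda_1].
\]
Next, apply Lemma~\ref{lem:cross} to the first formula of \eqref{eq:b} with
$pi=-r$. The class $t^{-r}\zeta\lambda_1$ supports a nonzero $d_{p^2}$ in
Theorem~\ref{thm:tate}, so the lemma applies. It gives
$\beta(f\,t^p\zeta\lambda_1\lambda_2)=\pm\partial[fb\,\zeta]$. Since $\phi$ acts as
the identity on $Q$, we obtain the two formulas on the left after rescaling the
generators.

Since $P_1=0$, the group $W_0\TC(R)$ injects into $N_0$. We have
$\theta\beta\lambda_2=0$, so $\beta\lambda_2$ lies in $\Xi_0$ and can be computed
over $p\ZZ_p$. Its value follows from Lemma~\ref{lem:boundary} and \eqref{eq:g}.

Suppose that $k\geq1$. The image in $V_*A$ of the class $\lambda_2$ for $j_\zeta$
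is a nonzero element of $\ker\Delta$, so it is a scalar multiple of $\lambda_2$.
By Recollection~\ref{rec:LL}(3), the right side of \eqref{eq:g} for $j_\zeta$ maps
to zero. Hence $g=0$. The class $\lambda_1\in W_{2p-1}\TC(R)$ lifts to $V_*\TC(R)$
for degree reasons. So $\lambda_1\in V_*A$ lifts to $F^0$, and with this lift
$b=0$. Finally, $\beta(\lambda_1\lambda_2)=0$ because $\beta$ is a derivation.

Suppose that $k=0$. Then $W_{2p-1}\TC(R)=\Xi_{2p-1}$, so we may again work over
$p\ZZ_p$. The class $\lambda_1\lambda-\lambda_1\lambda_2=g\lambda_1\zeta\mu$ is a
multiple of $d_p(t^{-p}\zeta\mu)$. It is therefore the leading term of a class in
$V_*\TC^-(R)$, and adding that class does not change the Bockstein. Now
Lemma~\ref{lem:boundary} and the second formula of \eqref{eq:b}, with $i=0$, give
the value of $\beta(\lambda_1\lambda_2)$.

To find $b$, use the same formula with $i=1$. The generator $[\zeta\lambda_2]$ of
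$P_{2p^2-2}$ is detected by $t^p\lambda_1\lambda_2$. Up to a unit, it is thus the
image of a class in $\pi_*F^p(W\otimes A)$ with leading term $t^p\lambda_1\lambda$.
By Lemma~\ref{lem:boundary}, $\beta[\zeta\lambda_2]$ is represented by a unit
multiple of $b\,t^{p^2}\lambda_2$. On the other hand, Lemma~\ref{lem:theta} gives
\[
\beta[\zeta\lambda_2]=-[\iota\lambda_2/\mu]=-\phi(\iota)[\lambda_2/\mu],
\]
and $[\lambda_2/\mu]$ is detected by $t^{p^2}\lambda_2$. So $b\doteq\phi(\iota)$,
whose support is $p\ZZ_p^\times$.
\end{proof}

\subsection{A transfer}
From now on $k=0$. To show that $g(0)\neq0$, we exhibit a $v_2$-torsion class in
degree $0$.

\begin{cnstr}\label{cnstr:tau}
Let $\mathcal D$ be the thick subcategory of $j_\zeta$-modules generated by
$j_\zeta$ and $\ZZ_\zeta$. The module $\ZZ_\zeta/p\simeq V\otimes j_\zeta$ is
perfect. So $p$ is invertible in $\mathcal D/\Perf(j_\zeta)$, and
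$\TC(j_\zeta)\to\TC(\mathcal D)$ is a $p$-adic equivalence. Base change followed by
restriction gives functors $\Perf(\ZZ_p)\to\Perf(\ZZ_\zeta)\to\mathcal D$, and
hence a map
\[
\tau\colon K(\ZZ_p)\to\TC(j_\zeta).
\]
The map $\ZZ_\zeta\otimes_{j_\zeta}\ell_p\to\ZZ_p$ is a $p$-adic equivalence, since
modulo $p$ it is $V\otimes\ell_p\simeq\FF_p$. So completed base change defines a
functor $\mathcal D\to\Perf(\ell_p)^{h\ZZ}$, and the composite of $\tau$ with
$\TC(j_\zeta)\to\TC(\ell_p)^{h\ZZ}$ is induced by restriction along the equivariant
map $\ell_p\to\ZZ_p$.
\end{cnstr}

The groups $V_nK(\ZZ_p)$ vanish for $n\geq2p$; see Recollection~\ref{rec:Z}. So
there is a unique class $\epsilon'\in W_{2p^2-1}K(\ZZ_p)$ with
$\beta\epsilon'=1$.

\begin{prop}\label{prop:g}
We have $g(0)\neq0$. Moreover, $\tau$ is nonzero on $V_{2p-1}K(\ZZ_p)$.
\end{prop}
\begin{proof}
Let $\chi=(1+p)^{p-1}$, the scalar by which $\Psi^{1+p}$ acts on $v_1$. As an
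equivariant module, the fiber of $\ell_p\to\ZZ_p$ is $\Sigma^{2p-2}\ell_p$ twisted
by the rank one local system on $B\ZZ$ with monodromy $\chi$. That local system has
class $1\pm\zeta\{\chi\}$, where $\{\chi\}\in K_1$ is the class of the unit $\chi$.
Hence $\tau(1)$ maps to $\pm\zeta\{\chi\}$ in $W_0\TC(\ell_p)^{h\ZZ}$. This class is
nonzero, even in $W_0\TC(\ZZ_p)^{B\ZZ}$, because $\chi$ generates
$W_1\TC(\ZZ_p)=\ZZ_p^\times/(\ZZ_p^\times)^p$.

Now $\tau(1)=\beta\tau(\epsilon')$. By Proposition~\ref{prop:beta},
$\theta\tau(\epsilon')$ is a nonzero scalar multiple of $\lambda_2$, and $\tau(1)$
is a nonzero scalar multiple of $g\,t^{p-1}\zeta\lambda_1$. Since $P_1=0$, the
group $W_0\TC(\ell_p)^{h\ZZ}$ injects into $W_0\TC^-(\ell_p)^{h\ZZ}$, which is the
stalk of $N_0$ at $0$. Therefore $g(0)\neq0$.

Let $\lambda_1^K\in V_{2p-1}K(\ell_p)$ have trace $\lambda_1$. By the projection
formula, $\theta\tau(\lambda_1^K\epsilon')$ maps to a nonzero multiple of
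$\lambda_1\lambda_2$ in $V_*\THH(\ell_p)$. So $\tau(\lambda_1^K\epsilon')$
generates $W_{2p^2+2p-2}\TC(j_\zeta)$. Its Bockstein is $\pm\tau(\lambda_1^K)$, and
this is nonzero by Proposition~\ref{prop:beta}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:TC} and~\ref{thm:k}]
Combine Propositions~\ref{prop:W}, \ref{prop:beta} and~\ref{prop:g} with
Lemma~\ref{lem:structure}. For $k=0$, rescaling four generators of $\Xi$ turns $b$
and $g$ into indicator functions. By Lemma~\ref{lem:functions}, the image of $bC'$
in $Q$ is $\overline Q$, and the image of $gC'$ is all of $Q$. This identifies
$\im\beta$.
\end{proof}

\section{Applications to the $K(1)$-local sphere}

We now feed Theorem~\ref{thm:TC} into \eqref{eq:levy} to prove
Theorem~\ref{thm:K}.

\begin{rec}[{\cite{BM,HM97,HM03}}]\label{rec:Z}
\begin{enumerate}
\item We have $\pi_*\THH(\ZZ_p)/p=\Lambda[\lambda_1]\otimes\FF_p[\mu_1]$ with
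$\mu_1=\sigma^2v_1$, and $\lambda_1$ lifts to $\TC(\ZZ_p)$. The Frobenius inverts
$\mu_1$. From some page on, the $C_p$-Tate spectral sequence of $\THH(\ZZ_p)/p$ has
finitely many nonzero rows.
\item The cofiber of $K(\ZZ_p)\to\TC(\ZZ_p)$ is $\Sigma^{-1}\ZZ_p$. On $V_*$, the
kernel of this map is $\Sigma^{2p-3}\FF_p$. The image has one basis element in each
of the degrees $0$, $2p-2$ and $1,3,\dots,2p-1$.
\item Multiplication by $v_1$ is a bijection
$K_n(\QQ_p;\ZZ/p)\to K_{n+2p-2}(\QQ_p;\ZZ/p)$ for $n\geq1$. In particular
$V_{2p}K(\QQ_p)=0$.
\end{enumerate}
\end{rec}

\begin{rec}[{\cite[Theorems 1.4, 1.5 and Section 7]{LL}}]\label{rec:stable}
In degrees $\leq4p-6$, the fiber of $\TC(j_\zeta)\to\TC(\ZZ_\zeta)$ is
$\Sigma^{2p-2}C$, and the cofiber of $K(\SP_p)\to K(j_\zeta)$ is
$\Sigma^{2p-2}(C/\FF_p)$. In the same range, the fiber of
$\TC(\SP_p)\to\TC(\ell_p)$ agrees with the fiber of $\ell_p\to\THH(\ell_p)$.
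\end{rec}

\begin{lem}\label{lem:trace}
The trace $V_nK(j_\zeta)\to V_n\TC(j_\zeta)$ is bijective for $n\geq2p-1$ and
injective for $n=2p-2$.
\end{lem}
\begin{proof}
By \eqref{eq:levy}, it is enough to show that the cofiber of
$K(\ZZ_p)\to\TC(\ZZ_\zeta)$ has no $V$-homology in degrees $\geq2p-1$. This holds
for $\Sigma^{-1}\ZZ_p$. So we must show that the split injection
$V_n\TC(\ZZ_p)\to V_n\TC(\ZZ_\zeta)$ is onto for $n\geq2p-1$.

Let $B=\THH(\ZZ_\zeta)=\THH(\ZZ_p)\otimes D$, so that
$\pi_*B/p=C\otimes\Lambda[\zeta,\lambda_1]\otimes\FF_p[\mu_1]$. By
Recollection~\ref{rec:D}, the Frobenius of $B$ is equivalent to the composite
\[
\THH(\ZZ_p)\otimes D\xrightarrow{\varphi\otimes1}\THH(\ZZ_p)^{tC_p}\otimes D
\to(\THH(\ZZ_p)\otimes D)^{tC_p},
\]
where $C_p$ now acts trivially on $D$. The second map is an equivalence by the last
statement of Recollection~\ref{rec:Z}(1), since $D$ is a sum of copies of $\SP$ and
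$\Sigma^{-1}\SP$. So the Frobenius of $B/p$ inverts $\mu_1$.

The proof of Lemma~\ref{lem:theta} now applies with $(\SP/p,V,\mu_1)$ in place of
$(V,W,\mu)$. It gives $V_*B^{t\TT}\cong(\pi_*B/p)[\mu_1^{-1}]$, with Tate
$E_2$-page $C'\otimes\Lambda[\zeta,\lambda_1][t^{\pm1}]$. The top row of this page
is row $2p-1$. Thus for $n\geq2p-1$ we have $V_nB^{h\TT}\cong\pi_nB/p$, the map
$\varphi$ is bijective, and $\can$ kills the multiples of $\mu_1$. It follows that
$\varphi-\can$ is bijective for $n\geq2p$. For $n=2p-1$ it is
\[
f\lambda_1+f'\zeta\mu_1\longmapsto
(\phi f-f|_{p\ZZ_p})[\lambda_1]+\phi(f')[\zeta\mu_1],
\]
whose kernel is $\FF_p\{\lambda_1\}$.
\end{proof}

\begin{prop}\label{prop:Kj}
The module $V_*K(j_\zeta)$ is the direct sum of
$\Sigma^{2p-3}\FF_p\oplus\Sigma^{2p-1}\FF_p$ and a free $\FF_p[v_2]$-module. The
generators of the free module are as in Theorem~\ref{thm:K}, except that there is
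only one in degree $1$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:trace}, a class is $v_2$-torsion exactly when its trace is. So by
Theorem~\ref{thm:TC}, the torsion in degrees $\geq2p-2$ is $\Sigma^{2p-1}\FF_p$.

By Recollection~\ref{rec:stable}, $V_{2p-2}K(j_\zeta)$ has countably infinite
dimension. For $n\leq2p-3$ we have $V_nK(j_\zeta)=V_nK(\ZZ_p)$ and
$V_n\TC(j_\zeta)=V_n\TC(\ZZ_\zeta)$. In these degrees, a class that vanishes in
$V_*\TC(\ZZ_p)$ has zero trace, so it is torsion. Any other class is nonzero in the
torsion free module $V_*\TC(\ell_p)$. Recollection~\ref{rec:Z}(2) now gives the
rest of the torsion, and the generators in degrees $\leq2p-3$. The quotient by the
torsion is bounded below, hence free.

For $n\geq2p-1$, put $n'=n-(2p^2-2)$. Then $(V_*K(j_\zeta)/v_2)_n$ is an extension
of $(\ker\beta)_n$ by the cokernel of
\[
V_{n'}K(j_\zeta)\to V_{n'}\TC(j_\zeta)/\mathrm{torsion}.
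\]
This cokernel vanishes unless $-2\leq n'\leq2p-2$. For $n'=-2$ it is
$Q/\overline Q=\FF_p$, and $(\ker\beta)_n=0$. For $-1\leq n'\leq2p-2$, the space
$(\ker\beta)_n$ is already infinite-dimensional. The remaining dimensions are those
of $\ker\beta$, which we read off from Theorem~\ref{thm:TC}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Write $\gamma\colon K(\FF_p)\to K(j_\zeta)$ for the map in \eqref{eq:levy}. It is
induced by base change to $\FF_p^{B\ZZ}$ followed by restriction
\cite[Section 2]{Levy}. So its composite with the trace is the transfer
$K(\FF_p)\to K(\ZZ_p)$ followed by $\tau$.

Since $K(\FF_p)\simeq\ZZ_p$, the group $V_nK(\FF_p)$ is $\FF_p$ for $n=0,2p-1$ and
is zero otherwise. The map $\gamma$ vanishes in degree $0$. The transfer has cofiber
$K(\QQ_p)$. By Recollection~\ref{rec:Z}(2) and (3), it is therefore an isomorphism
on $V_{2p-1}$. By Proposition~\ref{prop:g}, $\gamma$ is nonzero on $V_{2p-1}$. Its
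image is $v_2$-torsion, so it is the summand $\Sigma^{2p-1}\FF_p$ of
Proposition~\ref{prop:Kj}. We obtain an exact sequence
\begin{equation}\label{eq:ext}
0\to V_*K(j_\zeta)/\Sigma^{2p-1}\FF_p\to V_*K(L_{K(1)}\SP)\to\Sigma\FF_p\to0 .
\end{equation}

Let $x\in V_1K(L_{K(1)}\SP)$ be any lift of the generator on the right. We claim
that $x$ is not $v_2$-torsion. Since $V_{2p}\THH(\ell_p)=0$,
Recollection~\ref{rec:stable} shows that
$V_{2p-1}K(\SP_p)=V_{2p-1}\TC(\SP_p)$ injects into the torsion free module
$V_*\TC(\ell_p)$. So the torsion class in $V_{2p-1}K(j_\zeta)$ does not come from
$K(\SP_p)$. Consequently the composite
\[
\ZZ_p\simeq K(\FF_p)\xrightarrow{\gamma}K(j_\zeta)\to
\tau_{\leq4p-6}\bigl(K(j_\zeta)/K(\SP_p)\bigr)=\Sigma^{2p-2}(C/\FF_p)
\]
is not null. It must be $P^1\otimes f$ for some nonzero $f\in C/\FF_p$.

Let $Y$ be the cofiber of this composite. Since $P^1$ detects $\alpha_1$, the
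product of $\alpha_1$ with a generator of $\pi_1Y$ is a nonzero multiple of $f$.
This product is nonzero in $V_{2p-2}Y$, because $V_{2p-2}\ZZ_p=0$. The map
$K(L_{K(1)}\SP)\to Y$ sends $x$ to a generator of $V_1Y$, so $\alpha_1x\neq0$. By
\eqref{eq:ext} there is no $v_2$-torsion in degree $2p-2$. This proves the claim.

It follows that the torsion submodule of $V_*K(L_{K(1)}\SP)$ is
$\Sigma^{2p-3}\FF_p$, and the quotient by it is free. By \eqref{eq:ext}, passing
from $j_\zeta$ to $L_{K(1)}\SP$ adds one free generator in degree $1$ and removes
one of the infinitely many in degree $2p^2-1$. The theorem now follows from
Proposition~\ref{prop:Kj}.
\end{proof}

\end{document}
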